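\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ti}{\widetilde}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\hgt}{\operatorname{ht}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Standard Models and Boundedness of Singular Fibers in Fano Fibrations}
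\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a terminal Fano variety over the function field of a complex curve has a terminal model with relatively ample anticanonical divisor, irreducible fibers, and Gorenstein index bounded in terms of the dimension. In each dimension, the singular fibers of these models fall into finitely many families. This extends Corti's standard models of del Pezzo fibrations to all dimensions, with one necessary change: from relative dimension three on, multiple fibers cannot always be avoided. The models are found by minimizing a height attached to a log Fano pair, and we show that the minimum exists exactly when the pair is K-semistable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Before singular fibers can be classified, one has to choose a model of the fibration and know that its fibers come in finitely many families. For curves of positive genus the model is the minimal regular one. Its fibers were listed by Kodaira and N\'eron in genus one, and Artin and Winters \cite{AW71} proved finiteness in each genus $g\geq 2$. Reyes Bastidas \cite{Rey26} explains the tame case of this finiteness with stacks: the family extends to a stable one over a root stack of the base, and the minimal model is reached from the coarse space, or \emph{twisted model}, by resolving and then contracting. For certain abelian fibrations of higher dimension there is a classification in \cite{Kim26}.

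When the general fiber is a Fano variety, the choice of model is the main difficulty. The analogue of a minimal regular surface is a total space $X$ with terminal singularities and $-K_X$ ample over the base. Such a model is far from unique, and most choices are bad. For example, $\P^2$ degenerates with terminal total space to $\P(a^2,b^2,c^2)$ for every Markov triple $(a,b,c)$ \cite{HP10}, so neither the fibers nor the Gorenstein index are bounded.

Corti \cite{Cor96} showed that del Pezzo fibrations of degree at least two have \emph{standard models}: terminal models with integral fibers and Gorenstein index at most two. Koll\'ar \cite{Kol97} obtained the case of cubic surfaces by minimizing an invariant coming from geometric invariant theory. Corti's conjecture for degree one, where the index should divide six, was proved by Abban, Fedorchuk and Krylov \cite{AFK22}. All these proofs work with explicit equations for the surfaces. In this paper we construct standard models in every dimension.

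\begin{theorem}[See Theorem \ref{standard}]\label{intro-main}
For every $n\geq1$ there is an integer $m=m(n)$ with the following property. Let $B$ be a smooth complex curve and $X_\eta$ a terminal Fano variety of dimension $n$ over $\C(B)$. Then $X_\eta$ is the generic fiber of a flat projective morphism $X\to B$ such that
\begin{enumerate}
\item $X$ has terminal singularities;
\item every fiber is irreducible, of multiplicity at most $m$;
\item $-mK_X$ is Cartier and very ample over $B$;
\item the scheme-theoretic fibers belong to a bounded family that depends only on $n$.
\end{enumerate}
\end{theorem}

In particular, every Mori fiber space over a curve can be replaced, without changing its generic fiber, by one whose singular fibers lie in this bounded family. The constant $m$ is not explicit, so for $n=2$ we do not recover the sharp values above.

A twisted model does not by itself solve the problem. The root stack valuative criterion extends to stacks with good moduli spaces \cite{BIS25}, so it applies to K-semistable Fano varieties. But the resulting model is only klt, and after resolving it there are many ways to contract. We select a model by a numerical invariant instead. Let $B$ be projective, and let $(X,\Delta)\to B$ be a model of a log Fano pair with $-(K_X+\Delta)$ ample over $B$. Its \emph{height} is the degree of the CM line bundle,
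\[\hgt(X)=-(-K_{X/B}-\Delta)^{n+1}.\]
We minimize it over all such models, allowing any normal total space and no base change.

\begin{theorem}[See Propositions \ref{minimal-terminal} and \ref{local-volume}, and Theorem \ref{existence}]\label{intro-height}
A klt log Fano pair over $\C(B)$ has a model of minimal height if and only if it is K-semistable. Every such model has irreducible fibers, and every exceptional divisor centered in a fiber has positive discrepancy. Its local volumes are bounded below in terms of the dimension, the volume and the minimal log discrepancy of the generic fiber.
\end{theorem}

Theorem \ref{intro-main} needs no stability assumption, because a general boundary makes any klt Fano variety K-semistable.

Corti's models have reduced fibers and ours need not. This cannot be repaired: in higher dimension a twisted model may already be terminal, and its multiple fiber may be impossible to remove.

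\begin{theorem}[See Theorem \ref{multiple-fiber}]
For every $n\geq3$ there is a smooth Fano variety of dimension $n$ and Picard number one over $\C(t)$ such that every terminal model with relatively ample anticanonical divisor has a non-reduced fiber over $t=0$.
\end{theorem}

Several earlier ideas enter the proofs. That the minimal model program lowers the CM degree is due to Li and Xu \cite{LX14}, and Odaka \cite{Oda18} treats this degree as a height. Blum, Liu, Xu and Zhuang \cite{BLXZ25} develop a relative stability theory that produces optimal special fibers after base change. Our estimate of local volumes is a relative form of the argument of Fujita \cite{Fuj18} and Liu \cite{Liu18}. The bound on multiplicities in Theorem \ref{intro-main}(2) is not new: it holds for every terminal Fano fibration, by Mori and Prokhorov \cite{MP09} for $n=2$ and by Birkar \cite{Bir23} in general, and Birkar's theorem is an essential input here. Birkar and Qu \cite{BQ24} also bound the irrationality of the fibers of arbitrary models. The Markov examples show that bounds on the index, or on the fibers themselves, require a choice of model.

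Section \ref{sec-prelim} fixes notation and states the results we quote. In Section \ref{sec-lower} we attach new models to any divisor over a fiber and estimate their heights. Section \ref{sec-minimal} derives Theorem \ref{intro-height} from this estimate, and Section \ref{sec-standard} deduces Theorem \ref{intro-main}. The example is in Section \ref{sec-example}.

We work over $\C$ and follow the terminology of \cite{KM98}. Boundaries have rational coefficients, and Fano varieties are geometrically integral. We write $a(E;X,\Delta)$ for the discrepancy and $A(E;X,\Delta)=1+a(E;X,\Delta)$ for the log discrepancy. A pair is $\e$-lc if all its log discrepancies are at least $\e$.

\section{Models, Heights and Local Volumes}\label{sec-prelim}

Until the end of Section \ref{sec-minimal}, $B$ is a smooth projective curve with generic point $\eta$, and $(X_\eta,\Delta_\eta)$ is a projective klt pair of dimension $n\geq1$ over $\C(B)$ such that
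\[L_\eta=-K_{X_\eta}-\Delta_\eta\]
is ample. We put $V=L_\eta^n$. We fix a nonzero rational $n$-form on $X_\eta$. It determines compatible divisors $K_{Z/B}$ on all normal birational models $Z\to B$, so that $L_\eta$ is an actual $\Q$-divisor.

\begin{definition}
A \emph{model} is a normal variety $X$ with a projective morphism to $B$ and an identification of its generic fiber with $X_\eta$. We denote by $\Delta$ the closure of $\Delta_\eta$, by $X_b$ the fiber over a closed point $b$, and we set $L_X=-K_{X/B}-\Delta$. We call $X$ a \emph{Fano model} if $L_X$ is $\Q$-Cartier and ample over $B$. Its \emph{height} and its \emph{defect} are then
\[\hgt(X)=-L_X^{n+1},\qquad \theta(X)=\hgt(X)-\inf_{X'}\hgt(X')\in[0,\infty],\]
where $X'$ runs over all Fano models.
\end{definition}

Models over an open subset of $B$ are defined in the same way. Any two models agree over a dense open subset. So we may replace a Fano model near $b$ by any Fano model defined over a neighborhood of $b$, keeping it unchanged over $B\setminus\{b\}$, and the result is again a Fano model.

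A \emph{divisor over $b$} is a prime divisor $E$, on some normal birational model, that maps to $b$. Its \emph{multiplicity} is $h_E=\ord_E(t)$, where $t$ is a uniformizer at $b$. A Fano model $X$ is \emph{canonical over $b$} if $a(E;X,\Delta)\geq0$ for all divisors $E$ over $b$. We will use the following observation. If $Z$ is smooth, $\Theta$ is horizontal with coefficients at most one, and $\Theta+Z_b$ has simple normal crossing support, then
\begin{equation}\label{snc}
A(E;Z,\Theta)\geq\ord_E(Z_{b,\mathrm{red}})\geq1\qquad\text{for every $E$ over $b$.}
\end{equation}
Applied to a log resolution, this shows that a Fano model is canonical over all but finitely many points.

\begin{definition}
An \emph{extension} of $L_\eta$ is a $\Q$-Cartier $\Q$-divisor $P$ on a model $Y$ whose restriction to the generic fiber equals $L_\eta$. For a divisor $E$ over $b$, choose a resolution $\mu\colon Z\to Y$ on which $E$ appears, and let $d(E;P)$ be the coefficient of $E$ in $K_{Z/B}+\mu^*P$. For two extensions, we write $P\leq P'$ if this holds after pullback to a common resolution.
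\end{definition}

The number $d(E;P)$ is independent of $Z$. For a Fano model $X$ and $c\in\Q$ we have
\begin{equation}\label{d-rules}
d(E;L_X)=a(E;X,\Delta),\qquad d(E;P+cY_b)=d(E;P)+ch_E,
\end{equation}
and
\begin{equation}\label{shift}
(L_X+cX_b)^{n+1}=-\hgt(X)+(n+1)Vc.
\end{equation}

For a prime divisor $G$ over the geometric generic fiber $X_{\bar\eta}$ and a sufficiently divisible $m$, choose a basis of $H^0(X_{\bar\eta},mL_{\bar\eta})$ adapted to the filtration by $\ord_G$. Let $g_1,\dots,g_{N_m}$ be the orders of its elements. They are $O(m)$, and the limit
\[S(G)=\lim_m\frac{g_1+\dots+g_{N_m}}{mN_m}\]
exists. By the criterion of Fujita and Li \cite{Fuj19,Li17}, in the form given in \cite{BJ20}, the pair is \emph{K-semistable} if and only if $A(G;X_{\bar\eta},\Delta_{\bar\eta})\geq S(G)$ for all $G$.

\begin{theorem}[{\cite[Theorem 1.8]{CP21}}]\label{CP}
If $(X_\eta,\Delta_\eta)$ is K-semistable, every Fano model has non-negative height.
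\end{theorem}

Let $x$ be a closed point of a klt pair $(X,\Delta)$ of dimension $n+1$. For a divisor $E$ with center $x$, put $\mathfrak a_k(E)=\{\varphi\in\O_{X,x}:\ord_E\varphi\geq k\}$ and
\[\vol(E)=\lim_{k\to\infty}\frac{\dim\O_{X,x}/\mathfrak a_k(E)}{k^{n+1}/(n+1)!},\qquad
\nvol(x,X,\Delta)=\inf_E A(E;X,\Delta)^{n+1}\vol(E).\]
This is the local volume of \cite{Li18}. It is enough to take the infimum over divisors by \cite{LX20}.

\begin{theorem}[{\cite[Corollary 1.4]{XZ21}}]\label{XZ}
Every $\Q$-Cartier integral Weil divisor on $X$ has Cartier index at $x$ at most $(n+1)^{n+1}/\nvol(x,X,\Delta)$.
\end{theorem}

We need two theorems of Birkar.

\begin{theorem}[\cite{Bir19,Bir21}]\label{BAB}
Fix $n$ and $\e>0$. Over an algebraically closed field of characteristic zero, the $\e$-lc Fano varieties $F$ of dimension $n$ form a bounded family. There are rational numbers $v_0>0$ and $0<\alpha_0\leq1$, depending only on $n$ and $\e$, such that $(-K_F)^n\geq v_0$ and $(F,\alpha_0D)$ is lc for every effective $D\sim_\Q-K_F$.
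\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Bir23}}]\label{Birkar}
Fix $n$ and $\e>0$. There is $\delta=\delta(n,\e)>0$ with the following property. Let $X\to B$ be a contraction of relative dimension $n$ onto a smooth curve, and let $(X,\Theta)$ be an $\e$-lc pair with $K_X+\Theta\sim_\Q0$ over $B$ and $-K_X$ big over $B$. Then $(X,\Theta+\delta X_b)$ is lc for every $b\in B$.
\end{theorem}

Finally, we use \cite{BCHM10} in the following form. Let $(Z,\Theta)$ be a $\Q$-factorial klt pair, projective over a curve $U$, with $\Theta$ big over $U$. Suppose that $K_Z+\Theta\sim_\Q R\geq0$ over $U$. Then some $(K_Z+\Theta)$-MMP over $U$ terminates with a relatively semiample log canonical divisor, and it contracts only components of $R$. If $K_Z+\Theta$ is big over $U$, the log canonical model exists.

\section{Lowering the Height of a Model}\label{sec-lower}

The next lemma produces a Fano model from a condition at a single divisor. Its proof adapts the use of the minimal model program in \cite{LX14}. We do not put the reduced fiber in the boundary, and this gives canonical singularities without base change.

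\begin{lemma}\label{mmp}
Let $P$ be an extension of $L_\eta$ on a model $Y$, semiample over $B$. Suppose that $d(E;P)\leq0$ for some divisor $E$ over $b$. Then over some neighborhood $U$ of $b$ there is a Fano model $X'$ which is canonical over $b$ and satisfies $P\leq L_{X'}$ over $U$.
\end{lemma}

\begin{proof}
Let $\mu\colon Z\to Y$ be a log resolution of $(Y,\Delta+Y_b)$ on which $E$ appears. We work over an affine neighborhood $U$ of $b$, which we shrink as needed. Write
\begin{equation}\label{decomp}
K_{Z/B}+\Delta_Z+\mu^*P=D+\Gamma,
\end{equation}
where $D$ is supported on $Z_b$, and $\Delta_Z$ and $\Gamma$ are effective, horizontal, and without common components. On the generic fiber this reads $K_{Z_\eta}+\Delta_Z=\mu^*(K_{X_\eta}+\Delta_\eta)+\Gamma$. Hence $\Gamma$ is $\mu$-exceptional, $\mu_*\Delta_Z=\Delta$, and the coefficients of $\Delta_Z$ are less than one.

The coefficient of $E$ in $D$ is $d(E;P)\leq0$. So after adding a \emph{non-negative} rational multiple of $Y_b$ to $P$, we may assume that $D$ is effective and omits some component of $Z_b$. This change only strengthens the conclusion.

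Let $H\sim_\Q\mu^*P$ be $1/q$ times a general member of the free linear system $|q\mu^*P|$, for a large and divisible $q$. We may assume that $H$ is horizontal and that $\Delta_Z+H+Z_b$ has simple normal crossing support. Then $(Z,\Delta_Z+H)$ is klt, $H$ is big over $U$, and by \eqref{snc}
\begin{equation}\label{start-canonical}
a(E';Z,\Delta_Z+H)\geq0\qquad\text{for every $E'$ over $b$.}
\end{equation}

Since $K_Z+\Delta_Z+H\sim_\Q D+\Gamma$ over $U$, there is an MMP $Z\dashrightarrow Z_1$ which contracts only components of $D+\Gamma$ and makes $D_1+\Gamma_1$ semiample. Here the subscript denotes pushforward, and we write $\Delta_1$ for the pushforward of $\Delta_Z$. As $\Gamma$ is exceptional and the MMP preserves sections, the divisible multiples of $\Gamma_1$ have a one-dimensional space of sections on the generic fiber. Semiampleness gives $\Gamma_1=0$. Now $D_1$ is vertical and semiample, so it is a multiple of the fiber over $b$. The component omitted by $D$ has not been contracted, so $D_1=0$. Therefore
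\[K_{Z_1}+\Delta_1+H_1\sim_\Q0\quad\text{over }U.\]

For a small rational $\rho>0$, the pair $(Z_1,\Delta_1+(1+\rho)H_1)$ is klt, and its log canonical class $\rho H_1$ is big over $U$. Let $X'$ be its log canonical model over $U$. On the generic fiber, $Z\dashrightarrow Z_1$ contracts only $\mu$-exceptional divisors. Writing $P_1$ for the pushforward of $\mu^*P$, we get for divisible $m$
\[H^0(Z_\eta,m\mu^*L_\eta)\subseteq H^0(Z_{1,\eta},mP_1)\subseteq H^0(X_\eta,mL_\eta).\]
The outer terms agree, so the generic fiber of $X'$ is $X_\eta$. By \eqref{decomp}, the pushforward of $\mu^*P$ to $X'$ is $L_{X'}$. It is relatively ample by construction, so $X'$ is a Fano model. Since $\mu^*P$ is nef over $U$ and $Z\dashrightarrow X'$ is a birational contraction, the negativity lemma gives $P\leq L_{X'}$.

Let $H'$ be the pushforward of $H$ to $X'$. The pairs $(Z_1,\Delta_1+H_1)$ and $(X',\Delta+H')$ are crepant, because the log canonical class of the first is trivial over $U$. For every $E'$ over $b$ we obtain from \eqref{start-canonical}
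\[a(E';X',\Delta)\geq a(E';X',\Delta+H')=a(E';Z_1,\Delta_1+H_1)\geq a(E';Z,\Delta_Z+H)\geq0.\qedhere\]
\end{proof}

\begin{lemma}\label{compare}
Let $P\leq P'$ be extensions of $L_\eta$, with $P$ nef and $P'$ ample over $B$. Then $P^{n+1}\leq(P')^{n+1}$.
\end{lemma}

\begin{proof}
On a common resolution, $P'-P$ is effective and vertical. Thus $P'\cdot C\geq P\cdot C\geq0$ for a horizontal curve $C$, and $P'$ is nef. Hence $(P')^{n+1}-P^{n+1}=\sum_{i=0}^n(P'-P)\cdot(P')^i\cdot P^{n-i}\geq0$.
\end{proof}

\begin{corollary}\label{canonical-models}
Fano models exist. For every Fano model $X$ there is a Fano model $X'$, canonical over every point of $B$, with $\hgt(X')\leq\hgt(X)$.
\end{corollary}

\begin{proof}
Embed $X_\eta$ by a multiple of $L_\eta$, take the closure in a projective space over $B$, and normalize. This gives a model $Y$ with a relatively ample extension $P$, and $P=L_Y$ away from finitely many fibers. At each of these fibers apply Lemma \ref{mmp} to $P-cY_b$ with $c\gg0$, and glue.

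Given $X$, apply Lemma \ref{mmp} at each of the finitely many points over which $X$ is not canonical, with $P=L_X$ and $E$ a component of the fiber. We obtain $X'$ with $L_X\leq L_{X'}$. Add a large multiple of a fiber to both divisors and use Lemma \ref{compare} and \eqref{shift}.
\end{proof}

For a $\Q$-Cartier divisor $N$ on $X$ and a divisor $E$ on a resolution $\mu\colon Z\to X$, we abbreviate $\vol(\mu^*N-\tau E)$ to $\vol(N-\tau E)$. The following inequality is the source of all our results on minimal heights.

\begin{theorem}\label{key}
Let $X$ be a Fano model with finite defect, and let $E$ be a divisor over $b$. Let $\lambda,\tau\geq0$ be rational numbers such that
\[\tau\geq a(E;X,\Delta)+\lambda h_E.\]
Choose $c\in\Q$ such that $L_X+(c-\tau)X_b$ is ample, and put $N=L_X+cX_b$. Then
\[N^{n+1}-\vol(N-\tau E)\geq(n+1)V\lambda-\theta(X).\]
\end{theorem}

\begin{proof}
For sufficiently divisible $m$, let $\mathfrak b_m\subseteq\O_X$ be the base ideal of the sections of $mN$ that vanish to order at least $m\tau$ along $E$. Since $h_E\geq1$, this linear system contains $m\tau X_b+|m(N-\tau X_b)|$, and the second summand is very ample. So $\mathfrak b_m$ is cosupported in $X_b$, and its normalized blowup $Y$ is a model.

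Write $\mathfrak b_m\O_Y=\O_Y(-R_m)$, and let $M_m$ be the pullback of $N$ minus $R_m/m$. This is a semiample extension of $L_\eta$, equal to $L_X$ over $B\setminus\{b\}$. The volume of a big divisor is computed by moving self-intersection numbers \cite[Theorem 11.4.11]{Laz04}, so
\begin{equation}\label{fujita}
\limsup_m M_m^{n+1}=\vol(N-\tau E).
\end{equation}

As $\ord_E(\mathfrak b_m)\geq m\tau$, the rules \eqref{d-rules} give
\[d(E;M_m)\leq a(E;X,\Delta)+ch_E-\tau\leq(c-\lambda)h_E.\]
We may therefore apply Lemma \ref{mmp} to $P=M_m-(c-\lambda)Y_b$. Gluing the result to $X$ over $B\setminus\{b\}$, we get a Fano model $X'$ with
\[M_m\leq L_{X'}+(c-\lambda)X'_b.\]
By Lemma \ref{compare}, \eqref{shift} and the inequality $\hgt(X')\geq\hgt(X)-\theta(X)$,
\[M_m^{n+1}\leq-\hgt(X')+(n+1)V(c-\lambda)\leq N^{n+1}+\theta(X)-(n+1)V\lambda.\]
Now apply \eqref{fujita}.
\end{proof}

\begin{corollary}\label{point}
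Let $X$ be a Fano model with finite defect. Let $E$ be a divisor whose center on $X$ is a closed point, and suppose that $a=a(E;X,\Delta)\geq0$. Then for every rational $\lambda\geq0$,
\[(a+\lambda h_E)^{n+1}\vol(E)\geq(n+1)V\lambda-\theta(X).\]
\end{corollary}

\begin{proof}
Let $x$ be the center and take $\tau=a+\lambda h_E$. Vanishing to order $m\tau$ along $E$ imposes at most $\dim\O_{X,x}/\mathfrak a_{m\tau}(E)$ conditions on $H^0(X,mN)$. Hence $N^{n+1}-\vol(N-\tau E)\leq\tau^{n+1}\vol(E)$.
\end{proof}

\section{Singular Fibers of Models of Minimal Height}\label{sec-minimal}

We use Theorem \ref{key} in three ranges. Small $\lambda$ gives terminal singularities and irreducible fibers, $\lambda=1$ bounds the index, and large $\lambda$ detects K-semistability of the generic fiber.

\begin{proposition}\label{minimal-terminal}
Let $X$ be a Fano model of minimal height, and let $b\in B$.
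\begin{enumerate}
\item The fiber $X_b$ is irreducible.
\item Every divisor $E$ over $b$ that is exceptional over $X$ satisfies $a(E;X,\Delta)>0$.
\item If the center of $E$ is a closed point, then
\[a(E;X,\Delta)^n\,h_E\vol(E)\geq\Big(\frac n{n+1}\Big)^nV.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be any divisor over $b$ with $a(E;X,\Delta)\leq0$. This includes the components of $X_b$. Let $\mu\colon Z\to X$ be a resolution on which $E$ appears, and fix an ample $N=L_X+cX_b$. Since $\mu^*N$ is nef and big, differentiability of the volume \cite[Theorem A]{BFJ09} gives
\[N^{n+1}-\vol(N-\tau E)=(n+1)\,\tau\,(\mu^*N)^n\cdot E+o(\tau).\]
Apply Theorem \ref{key} with $\tau=\lambda h_E$ and $\theta(X)=0$, and let $\lambda$ tend to zero. We find
\[h_E\,(\mu^*N)^n\cdot E\geq V.\]
The left side vanishes when $E$ is exceptional, which proves (2). If $E_1,\dots,E_r$ are the components of $X_b$, then $V=N^n\cdot X_b=\sum_ih_{E_i}N^n\cdot E_i\geq rV$, which proves (1). For (3), take $\lambda=a(E;X,\Delta)/(nh_E)$ in Corollary \ref{point}.
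\end{proof}

\begin{example}
The model $\P^n\times B$ has height zero, so it has minimal height by Theorem \ref{CP}. The blowup of a point has $a=n$ and $h_E=\vol(E)=1$. Since $V=(n+1)^n$, inequality (3) is sharp.
\end{example}

\begin{proposition}\label{local-volume}
Suppose that $(X_\eta,\Delta_\eta)$ is $\e$-lc with $0<\e<1$, and let $\delta=\delta(n,\e)$ be as in Theorem \ref{Birkar}. Let $X$ be a Fano model which is canonical over every point and satisfies $\theta(X)\leq nV$. Then all components of fibers have multiplicity at most $1/\delta$, and for every closed point $x\in X$,
\[\nvol(x,X,\Delta)\geq\Big(\frac{\delta}{1+\delta}\Big)^{n+1}V.\]
\end{proposition}

\begin{proof}
The pair $(X,\Delta)$ is $\e$-lc, since horizontal divisors are seen on the generic fiber and the others have log discrepancy at least one. Let $H$ be $1/q$ times a general member of $|q(L_X+cX_b)|$, with $c$ large and $q$ large and divisible. Then $(X,\Delta+H)$ is still $\e$-lc, and Theorem \ref{Birkar} applies to it. So every divisor $E$ over a closed point of $B$ satisfies
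\[\delta h_E\leq A(E;X,\Delta).\]
This bounds the multiplicities. If $E$ has center $x$, Corollary \ref{point} with $\lambda=1$ gives
\[V\leq\big(a(E;X,\Delta)+h_E\big)^{n+1}\vol(E)\leq\Big(1+\frac1\delta\Big)^{n+1}A(E;X,\Delta)^{n+1}\vol(E).\]
Take the infimum over $E$.
\end{proof}

The proposition applies to models that are only close to minimal. This is what allows us to prove that the minimum is attained.

\begin{theorem}\label{existence}
The following are equivalent.
\begin{enumerate}
\item The pair $(X_\eta,\Delta_\eta)$ is K-semistable.
\item The heights of its Fano models are bounded below.
\item It has a Fano model of minimal height.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is Theorem \ref{CP}, and $(3)\Rightarrow(2)$ is clear.

$(2)\Rightarrow(3)$. By Corollary \ref{canonical-models}, there are Fano models $X_i$, canonical over every point, with $\theta(X_i)\to0$. We may assume that $\theta(X_i)\leq nV$. Choose $q$ such that $q\Delta_\eta$ is integral, so that $qL_{X_i}$ is a $\Q$-Cartier integral Weil divisor. By Proposition \ref{local-volume} and Theorem \ref{XZ}, there is an integer $I$ independent of $i$ such that $IqL_{X_i}$ is Cartier. The heights $\hgt(X_i)$ then lie in the discrete set $(Iq)^{-n-1}\Z$, so $\theta(X_i)=0$ for large $i$.

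$(2)\Rightarrow(1)$. Fix a Fano model $f\colon X\to B$. Let $G$ be a prime divisor over $X_{\bar\eta}$, with log discrepancy $A(G)$. There is a finite cover $B'\to B$ such that $G$ comes from a horizontal prime divisor, again denoted by $G$, on a log resolution $Z$ of $(X,\Delta)\times_BB'$. Choose a general point $b'\in B'$, with image $b$. Then the cover is \'etale at $b'$, and the fiber $Z_{b'}$ is smooth, has discrepancy zero, and has normal crossings with $G$ and with the crepant boundary.

For an integer $k\geq1$, take the monomial valuation with weights $(1,k)$ along a component of $Z_{b'}\cap G$. Its log discrepancy is $1+kA(G)$. Since the cover is \'etale at $b'$, it restricts to $\ord_{E_k}$ for a divisor $E_k$ over $b$ with
\[h_{E_k}=1,\qquad a(E_k;X,\Delta)=kA(G).\]

The filtration by $\ord_G$ on $f_*\O_X(mL_X)\otimes\O_{B',b'}$ consists of saturated submodules. So this module has a basis $s_1,\dots,s_{N_m}$ adapted to the filtration, with orders $g_1,\dots,g_{N_m}$. The monomial valuation of $t^is_j$ is at least $i+kg_j$. Fix a rational $\tau\geq kA(G)$ so large that $m\tau\geq kg_j$ for all $m$ and $j$, and let $N$ be as in Theorem \ref{key}. Vanishing to order $m\tau$ along $E_k$ then imposes at most $\sum_j(m\tau-kg_j)$ conditions on $H^0(X,mN)$. As $N_m\sim Vm^n/n!$, we get
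\[N^{n+1}-\vol(N-\tau E_k)\leq(n+1)V\big(\tau-kS(G)\big).\]
Theorem \ref{key} with $\lambda=\tau-kA(G)$ now gives
\[\theta(X)\geq(n+1)Vk\big(S(G)-A(G)\big).\]
Since $\theta(X)$ is finite and $k$ is arbitrary, $A(G)\geq S(G)$.
\end{proof}

\section{Existence of Standard Models}\label{sec-standard}

We now drop the stability assumption. We also allow the generic fiber to have worse than terminal singularities.

\begin{theorem}\label{standard}
For every $n\geq1$ and $0<\e\leq1$ there is an integer $m=m(n,\e)$ with the following property. Let $B$ be a smooth curve and $X_\eta$ an $\e$-lc Fano variety of dimension $n$ over $\C(B)$. Then $X_\eta$ has a model $f\colon X\to B$ such that
\begin{enumerate}
\item $-mK_X$ is Cartier and very ample over $B$, and $mD$ is Cartier for every $\Q$-Cartier integral Weil divisor $D$ on $X$;
\item every exceptional divisor over $X$ centered in a closed fiber has positive discrepancy, so that $X$ is terminal, canonical or $\e$-lc whenever $X_\eta$ is;
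\item every fiber is irreducible, of multiplicity at most $m$;
\item the schemes $X_b$ belong to a bounded family that depends only on $n$ and $\e$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $B$ is projective. Let $\alpha_0$ and $v_0$ be as in Theorem \ref{BAB}, and put $\gamma=\alpha_0/2$. Choose $q\geq2$ such that $-qK_{X_\eta}$ is very ample, and a general member $W$ of its linear system. As $\C(B)$ is infinite, we can take $W$ defined over $\C(B)$. Set
\[\Delta_\eta=\frac{1-\gamma}{q}\,W,\qquad\text{so that}\qquad L_\eta\sim_\Q-\gamma K_{X_\eta}\quad\text{and}\quad V\geq\gamma^nv_0.\]

The pair $(X_\eta,2\Delta_\eta)$ is lc by Bertini's theorem. Averaging log discrepancies with those of $X_\eta$ shows that $(X_\eta,\Delta_\eta)$ is $(\e/2)$-lc. If $D\sim_\Q L_{\bar\eta}$ is effective, then $(X_{\bar\eta},2D)$ is lc by the choice of $\gamma$, and averaging again shows that $(X_{\bar\eta},\Delta_{\bar\eta}+D)$ is lc. Therefore
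\[A(G;X_{\bar\eta},\Delta_{\bar\eta})\geq\sup_D\ord_G(D)\geq S(G)\]
for every $G$, and the pair is K-semistable.

By Theorem \ref{existence}, the pair has a Fano model $X$ of minimal height. Its fibers are irreducible by Proposition \ref{minimal-terminal}. The divisor $L_X+\gamma K_{X/B}$ is $\Q$-linearly trivial on the generic fiber, so it is $\Q$-linearly equivalent to a vertical divisor, and hence to a rational combination of fibers. It follows that $-K_X$ is $\Q$-Cartier and ample over $B$. Since $a(E;X)\geq a(E;X,\Delta)$, Proposition \ref{minimal-terminal} gives (2).

Proposition \ref{local-volume} gives the bound in (3), and a positive lower bound for $\nvol(x,X,\Delta)$ that depends only on $n$ and $\e$. By Theorem \ref{XZ}, there is $I=I(n,\e)$ such that $ID$ is Cartier for every $\Q$-Cartier integral Weil divisor $D$. For a large integer $c$, the Cartier divisor $N=-IK_X+cX_b$ is ample, and so is $N-K_X$. Koll\'ar's effective base point freeness and very ampleness \cite[Theorem 1.1 and Lemma 1.2]{Kol93} say that, on a projective klt variety, such a divisor has a very ample multiple $rN$ with $r$ depending only on the dimension. This proves (1), with $m$ a suitable multiple of $rI$.

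Finally, $f_*\O_X(-mK_X)$ embeds each fiber in a projective space of dimension $h^0(X_\eta,-mK_{X_\eta})-1$. By flatness, the image has the Hilbert polynomial of $(X_\eta,-mK_{X_\eta})$. Theorem \ref{BAB} leaves finitely many possibilities for this dimension and this polynomial. So the fibers are parametrized by finitely many Hilbert schemes, which proves (4).
\end{proof}

Theorem \ref{intro-main} follows by taking $\e=1$. For the next statement, a Mori fiber space is understood to have a $\Q$-factorial terminal total space.

\begin{corollary}
Every Mori fiber space of dimension $n+1$ over a curve has the same generic fiber as a Mori fiber space satisfying the conclusions of Theorem \ref{intro-main}.
\end{corollary}

\begin{proof}
The generic fiber is a terminal Fano variety whose rational class group is generated by the canonical class. Let $X$ be the model given by Theorem \ref{standard}. Its fibers are irreducible, so every Weil divisor on $X$ is $\Q$-linearly equivalent to a rational combination of $K_X$ and fibers. Thus $X$ is $\Q$-factorial of relative Picard number one.
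\end{proof}

\section{A Multiple Fiber That Cannot Be Removed}\label{sec-example}

Let $n\geq3$, and let $g_{2n-2}$ and $g_{2n}$ be general forms of the indicated degrees in $x_1,\dots,x_n$. Let $\pi\colon F\to\P^n$ be the double cover
\[y^2=x_0^{2n}+x_0^2\,g_{2n-2}+g_{2n}\qquad\text{in }\P(1,\dots,1,n).\]
It is a smooth Fano variety. Its Picard group is generated by $H=\pi^*\O(1)\sim-K_F$, and $H^n=2$. The fixed locus of the involution $\sigma\colon(x_0,y)\mapsto(-x_0,-y)$ is contained in
\[Q=\{x_0=y=0\}\cup\pi^{-1}(p_0),\qquad p_0=[1:0:\dots:0],\]
which has codimension two.

Let $\mu_2$ act on $F\times\A^1_u$ by $(\sigma,-1)$, and let $X\to\A^1_t$ be the quotient, where $t=u^2$. In the language of \cite{Rey26}, this is the twisted model of a smooth family over the root stack $[\A^1/\mu_2]$. The fixed locus has codimension at least three in $F\times\A^1$, so $X$ is $\Q$-factorial and terminal. Its central fiber is $X_0=2E_0$ with $E_0$ prime, and its generic fiber is the smooth Fano variety
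\[X_\eta\colon\quad ty^2=t^nx_0^{2n}+tx_0^2\,g_{2n-2}+g_{2n}.\]

\begin{theorem}\label{multiple-fiber}
Let $X'$ be a terminal model of $X_\eta$ over a neighborhood of $t=0$, with $-K_{X'}$ relatively ample. Then $X'_0$ has a component of multiplicity greater than one.
\end{theorem}

The proof rests on the following lemma. Pukhlikov \cite{Puk05} proved the corresponding statement at all points of a general double space of index one. Our $F$ is special because of its involution, so we give a proof along $Q$ using his methods.

\begin{lemma}\label{double-space}
Let $D\sim_\Q H$ be effective. Then $A(G;F,D)\geq1$ for every divisor $G$ over $F$ with center contained in $Q$.
\end{lemma}

\begin{proof}
By linearity we may assume that $D$ is a multiple of a prime divisor. The members of $|H|$ through a point have finite base locus, so the multiplicity of an effective cycle at any point is at most its $H$-degree.

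Suppose first that the center contains a point $x$ of $\{x_0=y=0\}$. Let $T\in|H|$ be the preimage of the tangent hyperplane to the branch divisor at $\pi(x)$. A hyperplane section of a smooth hypersurface has isolated singularities. So $T$ is a normal prime divisor with isolated singularities, and it is singular at $x$. If $D\neq T$, then
\[2\mult_xD\leq\mult_x(D\cdot T)\leq D\cdot T\cdot H^{n-2}=2.\]
Thus $\mult_xD\leq1$, and $(F,D)$ is canonical near $x$.

Now let $D=T$. The quadratic part of a local equation of $T$ is $y^2-q$, where $q$ is the second fundamental form of the branch divisor. This form is the direct sum of $g_{2n-2}(x)x_0^2$ and the second fundamental form of $\{g_{2n}=0\}\subset\P^{n-1}$. The vanishing of the latter at a point imposes $(n-1)(n-2)/2\geq n-2$ conditions on a hypersurface of dimension $n-2$. For general $g_{2n}$ it therefore happens at finitely many points at most, and a general $g_{2n-2}$ is nonzero there. Hence $q\neq0$, and $T$ has a singularity of type $cA$ at $x$, which is canonical. By inversion of adjunction $(F,T)$ is plt near $x$, so the integer $A(G;F,T)$ is positive.

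It remains to treat the case where the center is a point $x$ over $p_0$. Suppose that $A(G;F,D)<1$. Let $\Sigma$ be the preimage of a general plane through $p_0$. It is a smooth surface cut out by $n-2\geq1$ members of $|H|$ through $x$. Adding these members to $D$ makes the log discrepancy of $G$ negative, so $(\Sigma,D|_\Sigma)$ is not lc at $x$ by inversion of adjunction. In particular $\nu=\mult_xD|_\Sigma>1$. Blow up $x$, with exceptional curve $e$, and denote strict transforms by a superscript $+$. The pair $(\Sigma^+,D|_\Sigma^++(\nu-1)e)$ fails to be lc at some point $p\in e$, so
\begin{equation}\label{two-mults}
\nu+\mult_pD|_\Sigma^+>2.
\end{equation}

Let $C\subset\Sigma$ be the preimage of the line through $p_0$ in the direction $p$. On this line the branch equation has the form $x_0^{2n}+\beta x_0^2s^{2n-2}+\beta's^{2n}$. Since $n\geq3$, this is a square only if $\beta=\beta'=0$. Such lines form the codimension two locus $\{g_{2n-2}=g_{2n}=0\}$ among the lines through $p_0$, so our general plane contains none of them. Thus $C$ is integral. It is smooth at $x$, and $C^2=D\cdot C=2$. Write $D|_\Sigma=cC+\Omega$, where $\Omega$ does not contain $C$. Then
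\[2-2c=\Omega\cdot C\geq\mult_x\Omega+\mult_p\Omega^+=\nu+\mult_pD|_\Sigma^+-2c,\]
which contradicts \eqref{two-mults}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiple-fiber}]
We may assume that $X'_0$ has a component $E$ of multiplicity one. We show that $E_0$, which has multiplicity two, is then also a component of $X'_0$.

Work over a small affine neighborhood of $0$. Let $M'$ be $1/q$ times a general member of the free system $|-qK_{X'}|$, with $q$ large and divisible. We may assume that $M'$ is horizontal and does not contain the center of $E_0$. Let $M$ be its strict transform on $X$. Since $K_{X'}+M'\sim_\Q0$ and $X_0$ is irreducible, the pair $(X',M')$ is crepant to $(X,M+cX_0)$ for some $c\in\Q$. Comparing discrepancies at $E_0$ and at $E$ gives
\begin{equation}\label{NF}
2c=-a(E_0;X')\leq0,\qquad c=a(E;X,M).
\end{equation}

Let $\ti M$ be the pullback of $M$ to $F\times\A^1$, and let $F_0=F\times\{0\}$. Then $D=\ti M|_{F_0}$ is effective and $D\sim_\Q H$. Because $\ord_E(t)=1$, the double cover $F\times\A^1\to X$ is ramified at $E$. The divisor $\ti E$ above $E$ has $\ord_{\ti E}(u)=1$, and $\mu_2$ acts trivially on its function field. So the center of $\ti E$ is pointwise fixed and lies in $Q\times\{0\}$.

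Write $\mld(Q;\cdot)$ for the infimum of the log discrepancies of divisors with center in $Q$. Precise inversion of adjunction on smooth varieties \cite{EMY03} and Lemma \ref{double-space} give
\[\mld(Q\times\{0\};F\times\A^1,F_0+\ti M)=\mld(Q;F,D)\geq1.\]
The cover is \'etale in codimension one, so the ramification formula yields
\[2A(E;X,M)=A(\ti E;F\times\A^1,\ti M)=A(\ti E;F\times\A^1,F_0+\ti M)+1\geq2.\]
Thus $a(E;X,M)\geq0$, and \eqref{NF} forces $a(E_0;X')=0$. As $X'$ is terminal, $E_0$ is a divisor on $X'$.
\end{proof}

\end{document}
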